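\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
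\DeclareMathOperator{\src}{src}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Effective log abundance for compact K\"ahler pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a log canonical compact K\"ahler pair with $K_X+\Delta$ nef. We prove that $m(K_X+\Delta)$ is Cartier and globally generated for an integer $m$ which depends only on the dimension, on a DCC set containing the coefficients, and on the Iitaka volume. The dependence on the volume is necessary, already for smooth threefolds of numerical dimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program aims to make a pseudoeffective log canonical class nef, and the abundance theorem turns the nef class into a fibration. For compact K\"ahler threefolds the program was set up in \cite{HP16,CHP16}. Log abundance was then proved by Das and Ou \cite{DO1,DO2}, the last case being that of numerical dimension two. Their theorem was extended to slc threefolds in \cite{Das26} and to certain fourfolds in \cite{Jia26}. The recent preprint \cite{OAIa} treats all dimensions, see also \cite[Corollary 1.2]{HL26}. (It assumes logarithmic Iitaka subadditivity, which follows from projective log abundance \cite{OAIb} by \cite{Has20}.)

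\begin{theorem}[\cite{DO2} for threefolds, \cite{OAIa} in general]\label{thm:abundance}
Let $(X,\Delta)$ be a compact K\"ahler lc pair. If $K_X+\Delta$ is nef, then it is semi-ample.
\end{theorem}

Thus $K_X+\Delta\sim_\Q f^*A$, where $f\colon X\to Z$ is a fibration onto a projective variety and $A$ is an ample $\Q$-divisor. We call $f$ the \emph{canonical fibration}. The number $A^{\dim Z}$ is the \emph{Iitaka volume}; it equals $1$ if $Z$ is a point.

Theorem \ref{thm:abundance} does not say which multiple of $K_X+\Delta$ is free. Our main result bounds this multiple.

\begin{theorem}\label{thm:main}
Fix an integer $n$, a DCC set $\Phi\subseteq[0,1]\cap\Q$ and a number $v>0$. There is an integer $m=m(n,\Phi,v)>0$ with the following property. Let $(X,\Delta)$ be a compact K\"ahler lc pair of dimension $n$ with coefficients in $\Phi$, such that $K_X+\Delta$ is nef of Iitaka volume $v$. Then $m(K_X+\Delta)$ is Cartier and globally generated. More precisely,
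\[
\OO_X(m(K_X+\Delta))\cong f^*H,
\]
where $f\colon X\to Z$ is the canonical fibration and $H$ is very ample.
\end{theorem}

No bound on the Cartier index is assumed, and nothing is assumed on the fibers of $f$. One can drop neither the volume nor the K\"ahler condition, and an upper bound for the volume is not enough, see Examples \ref{ex:volume} and \ref{ex:kahler}. The proof does not give an explicit value of $m$. Since $H$ has degree $m^{\dim Z}v$, we obtain the following consequence.

\begin{corollary}
The log canonical models $Z$ of the pairs in Theorem \ref{thm:main} form a bounded family.
\end{corollary}

The closest earlier results concern projective pairs. When $K_X+\Delta$ is big, Theorem \ref{thm:main} is due to Hacon, McKernan and Xu \cite{HMX18}. When it is numerically trivial, the projective statement is the index theorem of \cite{OAIc,HLSb}. In between, \cite{OAId,HLSb} bound the denominators in the canonical bundle formula $K_X+\Delta\sim_\Q f^*(K_Z+B_Z+\M_Z)$, and find a uniform multiple which defines $f$ \emph{birationally}. Together with Birkar's boundedness theorem for generalized klt pairs \cite{Bir21}, this gives Theorem \ref{thm:main} for projective klt pairs. That argument stops at lc pairs, because generalized lc pairs of fixed volume are not bounded \cite{BH22}. The boundedness theorems for lc minimal models in \cite{Bir21,Bir22,HLSb} require an additional polarization with fixed invariants.

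We get around this by showing that a bounded multiple of the moduli part $\M$ is free, so that $Z$ carries an ordinary lc pair. There are two ingredients. The first is a general fact about line bundles.

\begin{theorem}\label{thm:uniform}
Let $\cZ\to T$ be a smooth projective morphism of complex schemes of finite type, and $L$ a line bundle on $\cZ$. Let $\Sigma$ be the set of closed points $t$ such that $L_t=\varphi^*H$ for some morphism $\varphi\colon\cZ_t\to Y$ to a projective variety and some ample line bundle $H$. Then there is an integer $l>0$ such that $L_t^{l}$ is globally generated for all $t\in\Sigma$.
\end{theorem}

Torsion points of an elliptic curve show that $H$ cannot be allowed to be a $\Q$-line bundle here. The second ingredient verifies this hypothesis for the moduli part, normalized as in Section \ref{sub:forms}.

\begin{theorem}\label{thm:moduli}
Fix integers $d$ and $p>0$. There is a positive multiple $q$ of $p$ with the following property. Let $X\to Z$ be a fibration of relative dimension at most $d$ from a compact K\"ahler variety onto a projective variety, and let $\omega$ be a klt-trivial relative form of degree $p$. Then $\M(\omega)$ descends to some smooth projective model of $Z$. On every such model $\Zb$, the divisor $q\M(\omega)_{\Zb}$ is integral, and its line bundle is the pullback of an ample line bundle by a morphism.
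\end{theorem}

For projective $X$, the semi-ampleness of $\M$ is the theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}, see also \cite{HLSa}. We use it, as well as their idea of controlling the monodromy of $\M$ by birational automorphisms of sources. The integrality of $q\M$ in that case is in \cite{OAId,HLSb}. What we add is the bound for the Cartier index on the ample model of $\M$, and the K\"ahler case.

Section \ref{sec:pre} states the results that we quote, several of which are recent preprints. Theorem \ref{thm:uniform} is proved in Section \ref{sec:uniform}. Sections \ref{sec:proj} and \ref{sec:kahler} treat the projective and the K\"ahler case of Theorem \ref{thm:moduli}, and Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Conventions}
A \emph{fibration} is a proper surjective morphism of normal varieties with connected fibers. Boundaries are effective $\Q$-divisors, and $a(E,X,\Delta)$ is the log discrepancy. A \emph{form of degree $p$} is a nonzero meromorphic section of $K_X^{\otimes p}$. We say that $m(K_X+\Delta)$ is Cartier if $m\Delta$ is integral and the associated reflexive sheaf is invertible. If the coefficients of an lc pair lie in a DCC set $\Phi\subseteq\Q$, then those obtained by repeated adjunction lie in a DCC set $D(\Phi)\subseteq\Q$, see \cite{HMX14}.

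\subsection{Known results}

\begin{theorem}\label{thm:known}
Fix $d$, a DCC set $\Phi\subseteq[0,1]\cap\Q$, an integer $q>0$ and $v>0$. There is an integer $r>0$ for which the following hold. In (1)--(3), $V$ is projective of dimension $e\le d$, and $B$ has coefficients in $\Phi$.
\begin{enumerate}
\item If $(V,B)$ is a connected slc pair with $K_V+B\equiv0$, then $r(K_V+B)$ is Cartier and trivial.
\item If $(V,B)$ is lc and $K_V+B$ is ample of volume $v$, then $r(K_V+B)$ is Cartier and very ample.
\item Let $(V,B+\M)$ be generalized lc, with $q\M$ b-Cartier and $K_V+B+\M_V$ big of volume at most $v$. Then $\M$ descends to a smooth projective birational model $\overline V$ having a very ample divisor $A$ with $A^e\le r$ and $\M_{\overline V}\cdot A^{e-1}\le r$.
\item Let $(V,B)$ be an algebraic lc pair, and $V\to T$ a projective fibration of relative dimension at most $d$ with $K_V+B\sim_{\Q,T}0$. If $S$ is a horizontal component of $\lfloor B\rfloor$, then a general fiber of $S\to T$ has at most $r$ irreducible components.
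\end{enumerate}
\end{theorem}

Item (1) is the index theorem \cite{OAIc,HLSb}; the coefficients lie in a finite set by \cite[Theorem 1.5]{HMX14}, and $K_V+B\sim_\Q0$ by \cite{Gon13}. Item (2) is \cite[Theorem 1.1]{HMX18}. Item (3) is the theorem on descent of nef divisors in \cite{Bir21}. For (4), see \cite{Bir22} and \cite[Theorem 8.2]{BQ26}.

\begin{theorem}[\cite{HX26}, see also \cite{HL26}]\label{thm:mmp}
A compact K\"ahler lc pair has a crepant, strongly $\Q$-factorial, compact K\"ahler dlt model. Let $(X,B)$ be a strongly $\Q$-factorial compact K\"ahler klt pair of dimension $n$. Every $(K_X+B)$-negative extremal ray is spanned by a curve $C$ with $-(K_X+B)\cdot C\le2n$. If $K_X+B$ is not pseudoeffective, then some $(K_X+B)$-MMP ends with a Mori fiber space. Its varieties are K\"ahler and its contractions are projective.
\end{theorem}

\begin{theorem}[{\cite{BGL22}, \cite[Corollary 1.4]{MWWZ}}]\label{thm:BB}
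A compact K\"ahler klt pair $(F,\Delta_F)$ with $K_F+\Delta_F\equiv0$ has a finite quasi-\'etale cover isomorphic to
\[
(R,\Delta_R)\times\prod Y_i\times\prod S_j\times T.
\]
Here $R$ is rationally connected (hence projective), the $Y_i$ are strict Calabi--Yau varieties of dimension at least $3$, the $S_j$ are irreducible symplectic varieties, and $T$ is a torus.
\end{theorem}

On a resolution of this product, the holomorphic $1$-forms come from $T$. The holomorphic $2$-forms are spanned by those of $T$ and by the symplectic forms $\sigma_j$ of the $S_j$.

\subsection{Relative forms and the moduli part}\label{sub:forms}
Let $f\colon X\to Z$ be a fibration of relative dimension $d$, with $X$ compact and $Z$ projective. A \emph{relative form} of degree $p$ is a nonzero meromorphic section $\omega$ of $K_{X/Z}^{\otimes p}$, taken on smooth models. We always assume that
\[
I_\omega(z):=\int_{X_z}|\omega_z|^{2/p}
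\]
is finite for general $z$. We call $\omega$ \emph{klt-trivial} if, for general $z$, the divisor $\Delta_z=-\frac1p\dv\omega_z$ is effective and $(X_z,\Delta_z)$ is klt.

Let $Q$ be a prime divisor on a smooth model of $Z$, with coordinates $t,z_2,z_3,\dots$ at a general point such that $Q=\{t=0\}$. Put $\Omega=\omega\wedge(\frac{dt}{t}\wedge dz_2\wedge\cdots)^p$, and take a log resolution of $\dv\Omega$ and $\dv t$. For its prime divisors $E$ dominating $Q$, we set
\[
A(E)=1+\tfrac1p\ord_E\Omega,\qquad e_E=\ord_Et,\qquad w_Q=\min_E\frac{A(E)}{e_E}.
\]
Near a general point of $Q$, there is a constant $C$ such that
\begin{equation}\label{eq:growth}
C^{-1}|t|^{2w_Q}\le I_\omega\le C|t|^{2w_Q}\bigl|\log|t|\bigr|^{d}.
\end{equation}
Indeed, locally $t=\prod x_i^{e_i}$, and the integrand is comparable to $\prod|x_i|^{2A_i}\prod|y_j|^{2B_j}$ times the Haar measure of the fiber, with all $B_j>0$. The upper bound follows from $\prod|x_i|^{2A_i}\le|t|^{2w_Q}$. The lower bound is obtained near a general point of a divisor which attains the minimum.

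We define the b-divisor $\M(\omega)=\sum w_QQ$. By \eqref{eq:growth}, it depends only on $I_\omega$ up to a constant factor, and it commutes with generically finite base change.

This is the usual moduli part. To see it, let $\xi$ be a rational top form on $Z$, and suppose that $\frac1p\dv(\omega\wedge\xi^p)+\Delta=f^*D$. If $d_Q$ is the coefficient of $Q$ in the pullback of $D$, then $a(E,X,\Delta)=A(E)+(1+\ord_Q\xi-d_Q)e_E$. Let $\lambda_Q=\min_E a(E,X,\Delta)/e_E$ be the lc threshold over the general point of $Q$. On every model $\mu\colon Z'\to Z$, with $K_{Z'}=\dv\xi$ and $B_{Z'}=\sum(1-\lambda_Q)Q$, we get
\begin{gather}
\mu^*D=K_{Z'}+B_{Z'}+\M(\omega)_{Z'},\label{eq:cbf}\\
a(E,X,\Delta)-\lambda_Qe_E=A(E)-w_Qe_E.\label{eq:lct}
\end{gather}

\begin{theorem}\label{thm:bfmt}
Assume that $X$ is projective and that $\omega$ is klt-trivial.
\begin{enumerate}
\item \textup{\cite{BFMT}} $\M(\omega)$ descends to a semi-ample $\Q$-divisor on some smooth projective model of $Z$.
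\item \textup{\cite[Theorem 3.3]{Amb05}} If $\M(\omega)\equiv0$, then the family $(X_z,\Delta_z)$ becomes generically a product after a generically finite base change.
\end{enumerate}
\end{theorem}

\subsection{Sources}
Let $V\to C$ be an algebraic projective fibration onto a point or a smooth curve, and let $c\in C$. Let $\tau$ be a form of even degree $q$ such that, near $V_c$, the divisor $B=-\frac1q\dv\tau$ is effective and $(V,B)$ is lc. If $C$ is a curve, assume that $\Supp V_c\subseteq\lfloor B\rfloor$. Choose a minimal lc center $S$ over $c$ on a dlt model, allowing the whole space if $C$ is a point. The residue $\tau_S$ defines a klt pair on $S$. We write
\[
\src_c(V,\tau)=[S,\tau_S]
\]
for its class up to birational maps which preserve the form. We use the following facts from \cite[Theorems 4.40, 4.45 and Proposition 4.69]{Kol13}.
\begin{itemize}
\item[(S1)] The source depends only on the birational class of $(V,\tau)$ over $C$.
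\item[(S2)] It may be computed on the normalization of any lc center which meets $V_c$, provided that the pair is snc at its generic point and that this normalization has connected fibers over $C$.
\end{itemize}
By (S2), the source is also defined for a connected projective slc pair with a generator of $q(K+B)$. Indeed, such a pair is connected in codimension one, and the two residues along a double divisor agree. Also by (S2), if $(V,B)\to C$ is a normal locally stable family over a curve and $\tau$ generates $q(K_{V/C}+B)$, then
\begin{equation}\label{eq:src}
\src(V_c,\tau_c)=\src_c\bigl(V,\tau\wedge(dt/t)^q\bigr),
\end{equation}
where $t$ is a local parameter at $c$.

\section{Semi-ampleness in bounded families}\label{sec:uniform}

We prove Theorem \ref{thm:uniform} by showing that $L$ is semi-ample on the generic fiber. The following criterion reduces this to a count of sections.

\begin{lemma}\label{lem:criterion}
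Let $L$ be a line bundle on a projective scheme $W$ over a field of characteristic zero. Assume that on every nonempty closed subscheme, some positive power of $L$ has a section which is not nilpotent. Then $L$ is semi-ample.
\end{lemma}

\begin{proof}
By Noetherian induction, we may assume that $L$ is semi-ample on all closed subschemes with smaller support. After replacing $L$ by a power, choose a non-nilpotent $s\in H^0(W,L)$ such that $s$ and $s^2$ have the same annihilator. Let $\cI$ be the ideal generated by $s$, and $W_j$ the subscheme defined by $\cI^{j+1}$. We may assume that $W_0\neq\emptyset$. Then $L|_{W_j}$ is semi-ample, and $s^j$ identifies $\cI\otimes L^k$ with $\cI^{j+1}\otimes L^{k+j}$. Set
\[
R_j=\bigoplus_{k\ge0}H^0(W_j,L^k),\quad H_k=H^1(W,\cI\otimes L^k),\quad G=\bigoplus_{k\ge1}H^1(W_0,\cI/\cI^2\otimes L^k).
\]
For $k\ge1$ we have an injection $H_k/sH_{k-1}\subseteq G_k$.

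\medskip\noindent\textit{Step 1.} We compare the rings $R_j$. Since $L|_{W_j}$ is semi-ample, $R_j$ is finitely generated, and the map $\Spec_{W_j}\bigoplus_{k\geq 0}L^k\to\Spec R_j$ is proper and surjective with geometrically connected fibers. Hence $G$ is a finite $R_j$-module. For $i\ge j$, the domains of these maps differ by a nilpotent thickening. So $\Spec R_j\to\Spec R_i$ is a finite universal homeomorphism. In characteristic zero, its residue field extensions are trivial. We identify all these spectra. The support, the associated points and the local lengths of an $R_j$-module are then unchanged when we regard it as an $R_i$-module.

\medskip\noindent\textit{Step 2.} Let $T_j\subseteq G$ be the image of $\bigoplus_{k\ge1}\ker(s^j\colon H_k\to H_{k+j})$. We show that this increasing chain stabilizes. Note that $T_j$ is the image of the connecting maps of
\[
0\to\cI^{j+1}/\cI^{j+2}\to\cI/\cI^{j+2}\to\cI/\cI^{j+1}\to0,
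\]
twisted by $L^{k+j}$. These are $\OO_{W_j}$-modules, so $T_j$ is an $R_j$-submodule of $G$.

For $i\ge j$, the support of $T_i/T_j$ is a union of closures of associated points of $G/T_j$. Therefore $\Gamma_j=\bigcup_i\Supp(T_i/T_j)$ is closed. These sets decrease, so they are constant for $j\ge j_0$. Suppose that $\Gamma_{j_0}$ has a generic point $\mathfrak p$. Every $(T_i/T_{j_0})_{\mathfrak p}$ lies in the largest submodule of finite length of $(G/T_{j_0})_{\mathfrak p}$. By Step 1, the length of this submodule is the same over all the rings $(R_i)_{\mathfrak p}$. Hence the chain $(T_i)_{\mathfrak p}$ stabilizes, and $\mathfrak p\notin\Gamma_i$ for large $i$. This contradiction shows that $T_i=T_{j_0}$ for $i\ge j_0$.

\medskip\noindent\textit{Step 3.} Enlarge $j_0$ so that $s^{j_0}$ kills the $s$-power torsion of the finite dimensional space $H_0$. By Step 2, an $s$-power torsion element of $H_k$, with $k\ge1$, can be written as $y_0+sy_1$, where $s^{j_0}y_0=0$ and $y_1\in H_{k-1}$ is $s$-power torsion. By induction, $s^{j_0}$ kills the $s$-power torsion of $H_k$ for all $k\ge0$.

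Let $k\ge j_0$, and let $x\in H^0(W_0,L^k)$ be a section which extends to $W_{j_0}$. The obstruction $\partial x\in H_k$ to extending it to $W$ has the form $s^{j_0}y$ with $y\in H_{k-j_0}$. Since $s\,\partial x=\partial(sx)=0$, the element $y$ is $s$-power torsion. Thus $\partial x=0$. For suitable $k$, such sections $x$ have no common zero on $W_0$. Their extensions and $s^k$ generate $L^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By Noetherian induction, we may assume that $T$ is integral and affine and that $\Sigma$ is dense. It then suffices to show that $L$ is semi-ample on the geometric generic fiber. We check the hypothesis of Lemma \ref{lem:criterion} for a nonempty closed subscheme $W$ of this fiber, with nilradical $\mathfrak n$.

Shrinking $T$ and taking finite covers preserve the density of $\Sigma$. We do so finitely many times below, in order to spread out subschemes and sheaves to flat families. Fix a relatively very ample divisor $A$. For $t\in\Sigma$, write $L_t=\varphi^*H$ with $\varphi\colon\cZ_t\to Y$. The letter $C$ denotes constants independent of $t\in\Sigma$ and of $k\ge1$.

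\medskip\noindent\textit{Step 1.} Let $\cF$ be a coherent sheaf on $\cZ$, flat over $T$. Resolve it by sums of powers of $\OO(-A)$ and apply Kodaira vanishing. As $L_t$ is nef, for all $a$ larger than a constant we get
\begin{equation}\label{eq:chi}
h^0(\cF_t(aA)\otimes L^k)=\chi(\cF_t(aA)\otimes L^k)\qquad(t\in\Sigma,\ k\ge0).
\end{equation}
The right side is a polynomial in $k$ independent of $t$. By the projection formula, it is the Hilbert polynomial of $\varphi_*\cF_t(aA)$ with respect to $H$.

\medskip\noindent\textit{Step 2.} The number $e=\dim\varphi(W_t)$ is independent of $t\in\Sigma$, since it is determined by intersection numbers of $L$ and $A$. For a coherent sheaf $\cG$ supported in $\varphi(W_t)$, let $\mu(\cG)\in\Z_{\ge0}$ be the coefficient of $k^e/e!$ in its Hilbert polynomial. We claim that, for $\cF$ supported on $W$,
\begin{equation}\label{eq:upper}
h^0(\cG\otimes H^k)\le\mu(\cG)\frac{k^e}{e!}+Ck^{e-1}\quad\text{for every coherent }\cG\subseteq\varphi_*\cF_t,
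\end{equation}
with $C$ independent of $\cG$.

A filtration of $\cF$ induces one of $\cG$, and $\mu$ is additive. So we may assume that $\cF=\OO_V(aA)$, where $a$ is large and $V$ has integral fibers. If $\dim\varphi(V_t)<e$, the claim follows from \eqref{eq:chi}. If $e=0$, it is trivial. Assume that $\dim\varphi(V_t)=e>0$, and let $B$ be the normalization of $\varphi(V_t)$.

Let $V'$ be the normalization of a general $e$-dimensional intersection of $V_t$ with members of $|A|$. The map $V'\to B$ is generically finite, say of degree $\delta$. We have $\delta\,(H^e\cdot B)=L^e\cdot V'=:\delta_0$, so $\delta\le\delta_0$. As $t$ and the intersection vary, the $V'$ form one irreducible family, on whose generic member $L$ is nef and big. Hence there is a fixed $c$ such that $cL-A$ has a nonzero section $u$ on $V'$. Applying \eqref{eq:chi} to this family, we also get $h^0(V',L^k)\le\delta_0k^e/e!+Ck^{e-1}$.

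Choose sections $x_0,x_1$ of $A$ such that $x_1/x_0$ generates $\C(V')$ over $\C(B)$. The sections $b_i=x_1^ix_0^{\delta_0-i}u^{\delta_0}$ of $L^{c\delta_0}$, for $0\le i<\delta$, are linearly independent over $\C(B)$. They embed $H^0(B,H^k)^{\oplus\delta}$ in $H^0(V',L^{k+c\delta_0})$. Thus
\begin{equation}\label{eq:B}
h^0(B,H^k)\le(H^e\cdot B)\frac{k^e}{e!}+Ck^{e-1}.
\end{equation}
Now consider the $\OO_Y$-linear maps
\[
\varphi_*\OO_{V_t}(aA)\to\OO_B\otimes H^{c(a+\delta_0)},\qquad x\mapsto\operatorname{Tr}_{V'/B}(x|_{V'}\,u^ab_i).
\]
As $i$ and $V'$ vary they have no common kernel, because the trace form is non-degenerate. If $\cG$ has rank $\rho$ on $\varphi(V_t)$, then $\rho$ of them embed the torsion-free sheaf $\cG$ in $(\OO_B\otimes H^{c(a+\delta_0)})^{\oplus\rho}$. Since $\mu(\cG)=\rho\,(H^e\cdot B)$ is bounded by \eqref{eq:chi}, the claim follows from \eqref{eq:B}.

\medskip\noindent\textit{Step 3.} For large $a$, a general section of $aA$ gives an exact sequence $0\to\OO_W\to\OO_W(aA)\to\cF\to0$. Apply \eqref{eq:chi} to the middle term, and \eqref{eq:upper} to the image of $\varphi_*\OO_{W_t}(aA)\to\varphi_*\cF_t$. We obtain
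\[
h^0(W_t,L^k)\ge\mu(\varphi_*\OO_{W_t})\frac{k^e}{e!}-Ck^{e-1}.
\]
On the other hand, \eqref{eq:upper} gives
\[
h^0(\mathfrak n_t\otimes L^k)\le\mu(\varphi_*\mathfrak n_t)\frac{k^e}{e!}+Ck^{e-1}.
\]
The support of $\varphi_*\OO_{W_t}/\varphi_*\mathfrak n_t$ is $\varphi(W_t)$, so the two multiplicities differ by at least $1$. Hence there is a single $k$ with $h^0(W_t,L^k)>h^0(\mathfrak n_t\otimes L^k)$ for all $t\in\Sigma$. Both sides are constant on a dense open subset of $T$. So the inequality holds on the generic fiber, and $L^k|_W$ has a non-nilpotent section.
\end{proof}

\section{The moduli part of a projective fibration}\label{sec:proj}

We first deduce a bound for pluricanonical representations from the slc index theorem.

\begin{lemma}\label{lem:rep}
Fix $d$ and a DCC set $\Phi\subseteq\Q$. There is an even integer $q_0>0$ with the following property. Let $(S,B)$ be a projective klt pair of dimension at most $d$ with coefficients in $\Phi$. Let $\tau$ be a form of degree $q\in q_0\Z$ with $\dv\tau=-qB$. If $[S,\tau]=[S,\zeta\tau]$ for some $\zeta\in\C^*$, then $\zeta=1$.
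\end{lemma}

\begin{proof}
By Theorem \ref{thm:known}(1), there is a form $\tau_0$ of a fixed even degree $p$ with $\dv\tau_0=-pB$. Let $g\colon S\bir S$ be birational with $g^*\tau_0=\zeta_0\tau_0$. We have to bound the order of $\zeta_0$. Replace $(S,B)$ by a $\Q$-factorial terminalization. The coefficients of $B$ are then in $\frac1p\Z$, and $g$ is an isomorphism in codimension one.

Choose an ample Cartier divisor $A$ such that $g^*A$ and $g_*A$ are Cartier. The ring
\[
R=\bigoplus_{a,b\ge0}R_{a,b},\qquad R_{a,b}=H^0(S,aA+bg^*A)\cong H^0(S,ag_*A+bA),
\]
is finitely generated by \cite{BCHM}, since $A$ and $g^*A$ are big and $K_S+B\sim_\Q0$. Let $V=\operatorname{Proj}R$ for the total degree. This is a birational contraction of $\PP(\OO(A)\oplus\OO(g^*A))$. Therefore the form $\tau_0\wedge(dx/x)^p$, where $x$ is a fiber coordinate, defines an lc pair on $V$.

The locus of $V$ where some element of some $R_{a,0}$, $a>0$, does not vanish is the total space of a line bundle over $S$. The same holds for the $R_{0,b}$, by the second description of $R$. Let $S_0$ and $S_\infty$ be the two zero sections. They are disjoint copies of $S$, and $\OO_V(1)$ restricts to $A$ on both. The residues on them are $\tau_0$ and $g_*\tau_0=\zeta_0^{-1}\tau_0$.

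Glue $S_0$ to $S_\infty$ by the identity of $S$. A power of $\OO_V(1)$ descends, so the result is projective. Along the double locus it is locally the product of $(S,B)$ with a node. We obtain an slc pair of dimension at most $d+1$, with coefficients in $\frac1p\Z$ and numerically trivial log canonical class. By Theorem \ref{thm:known}(1), this class has a generator in a fixed degree $q_0\in p\Z$. Its pullback to $V$ is proportional to $(\tau_0\wedge(dx/x)^p)^{q_0/p}$ and has equal residues on $S_0$ and $S_\infty$. Hence $\zeta_0^{q_0/p}=1$.
\end{proof}

\begin{proposition}\label{prop:proj}
Theorem \ref{thm:moduli} holds if $X$ is projective.
\end{proposition}

\begin{proof}
Let $q=pq_0$, where $q_0$ is given by Lemma \ref{lem:rep} for the set $D(\frac1p\Z\cap[0,1])$. By Theorem \ref{thm:bfmt}(1), a model $\Zb$ exists, and on any such model $M=\M(\omega)_{\Zb}$ is semi-ample.

\medskip\noindent\textit{Step 1.} We recall the construction of a locally stable model. Semistable reduction \cite{AK00,ALT} gives a generically finite morphism $\pi\colon Z^+\to\Zb$ from a smooth projective variety, and a semistable model of the pulled back family. Equip it with the horizontal polar part of $\frac1p\dv\omega$, which we may assume to lie in the toroidal boundary. This pair has a good minimal model $f^+\colon(X^+,\Delta^+)\to Z^+$ by \cite[Theorems 1.1 and 2.12]{HX13}, and it is still locally stable \cite[Chapter 4]{Kol23}. The relative ample model is birational over $Z^+$, and it equals $Z^+$ because $f^+$ is equidimensional. The discriminant is zero, so \eqref{eq:cbf} gives
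\begin{equation}\label{eq:plus}
\tfrac1p\dv\omega+\Delta^+=(f^+)^*\pi^*M .
\end{equation}
All this is preserved by further base change, so we may assume that $\pi$ is generically Galois, with group $G$ acting on $Z^+$.

The fibers $(X_z^+,\Delta^+_z)$ are connected slc pairs. Apply \eqref{eq:src} over a general curve through $z$. We see that the source of each fiber has coefficients in $D(\frac1p\Z\cap[0,1])$, so Lemma \ref{lem:rep} applies to it.

\medskip\noindent\textit{Step 2.} We show that $qM$ is integral. Let $w$ be the coefficient of a prime divisor $Q$ in $M$, and $C_0\subseteq\Zb$ a general curve meeting $Q$ transversally at $x$. Choose a Galois cover $C\to C_0$ which factors through $Z^+$, and a point $c$ over $x$ whose ramification index $k$ satisfies $kqw\in\Z$. Let $s$ be a local parameter at $c$. By \eqref{eq:plus}, $\tau=s^{-kqw}\omega^{q/p}$ generates $q(K_{X_C^+/C}+\Delta_C^+)$ near the fiber over $c$.

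A generator of the inertia group acts birationally on $X_C^+$ and fixes $\omega$. It multiplies $\tau\wedge(ds/s)^q$ by a function on $C$ with value $\varepsilon^{-kqw}$ at $c$, where $\varepsilon$ is a primitive $k$-th root of unity. By (S1) and Lemma \ref{lem:rep}, this value is $1$. Thus $qw\in\Z$.

\medskip
Set $L=\OO_{\Zb}(qM)$. By \eqref{eq:plus}, $q(K_{X^+/Z^+}+\Delta^+)$ is Cartier and is the pullback of $L$. A point $z\in Z^+$ and a nonzero vector $u\in L_{\pi(z)}$ thus determine a generator $\omega_u$ on $X_z^+$. Put $\mathfrak s(z,u)=\src(X_z^+,\omega_u)$.

\medskip\noindent\textit{Step 3.} Let $\gamma\colon\Gamma\to Z^+$ be a morphism from a smooth projective curve, and $u$ a nowhere vanishing section of $\gamma^*\pi^*L$. We claim that $\mathfrak s(\gamma(c),u(c))$ is independent of $c\in\Gamma$. We are free to replace $\Gamma$ by a finite cover.

Let $(V,B)$ be a dlt model of a component of the normalization of $X^+_\Gamma$, and let $(S,B_S)$ be a minimal lc center, possibly $V$ itself. Since $(V,B+V_c)$ is lc for all $c$, both $V$ and $S$ dominate $\Gamma$ and are locally stable over it. Their Stein factorizations are \'etale over $\Gamma$, so we may assume that their fibers are connected. The section $u$ gives a generator $\tau$ of $q(K_{V/\Gamma}+B)$, with residue $\tau_S$. Each component of $V_c$ which is not exceptional is birational to a component of $X^+_{\gamma(c)}$. Hence (S2) and \eqref{eq:src} give
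\[
\mathfrak s(\gamma(c),u(c))=\src_c\bigl(V,\tau\wedge(dt/t)^q\bigr)=\src(S_c,\tau_{S,c}).
\]
The relative form $\tau_S$ is klt-trivial, and $\M(\tau_S)=0$. By Theorem \ref{thm:bfmt}(2), after a base change $(S,B_S)$ is generically a product $(F,B_F)\times\Gamma$. Write $\tau_S=h\tau_F$ with $h\in\C(\Gamma)$. Then $\dv h=q\M(\tau_S)=0$, so $h$ is constant. By \eqref{eq:src} and (S1), $\src(S_c,\tau_{S,c})=[F,h\tau_F]$ for every $c$. The claim follows.

\medskip\noindent\textit{Step 4.} We show that $\mathfrak s(z,u)$ depends only on $u$. By Step 3, it is constant when $z$ moves in a connected component of a fiber of $\pi$. The group $G$ permutes these components transitively. Moreover, by \eqref{eq:src} and (S1), we may compute $\mathfrak s(z,u)$ from the generic fiber of the family over a general curve $C$ through $z$. For $g\in G$, the curves $C$ and $gC$ have the same map to $\Zb$, so they give the same generic fiber and the same form. Thus $\mathfrak s(gz,u)=\mathfrak s(z,u)$. We write $\mathfrak s(u)$ for this class.

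\medskip\noindent\textit{Step 5.} Let $\varphi\colon\Zb\to Y$ be the fibration defined by $M$, with $L^k=\varphi^*H_k$ and $H_k$ ample. Fix $y\in Y$ and a generator of $H_k$ near $y$. Its $k$-th roots in $L$ form a $\mu_k$-torsor over a neighborhood of the connected set $\varphi^{-1}(y)$. Let $\widetilde F$ be the restriction of this torsor to $\varphi^{-1}(y)$. Every irreducible curve in $\widetilde F$ is dominated by a curve as in Step 3. As $\widetilde F$ is projective, $\mathfrak s$ is constant on its connected components. If $u$ and $\zeta u$ lie in the same component, then $\zeta=1$ by Lemma \ref{lem:rep}.

The torsor is therefore trivial over $\varphi^{-1}(y)$, and hence over $\varphi^{-1}(U)$ for a Euclidean neighborhood $U$ of $y$. So $L$ is trivial on $\varphi^{-1}(U)$. It follows that $H=\varphi_*L$ is an ample line bundle with $L=\varphi^*H$.
\end{proof}

\section{From K\"ahler to projective fibrations}\label{sec:kahler}

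Since $\M(\omega)$ is determined by $I_\omega$, Theorem \ref{thm:moduli} follows from Proposition \ref{prop:proj} and the next statement.

\begin{proposition}\label{prop:twin}
Let $f\colon X\to Z$ and $\omega$ be as in Theorem \ref{thm:moduli}. Then there are a projective variety $X^\flat$, a fibration $X^\flat\to Z$ of relative dimension at most $d$, and a klt-trivial relative form $\omega^\flat$ of degree $p$, such that $I_{\omega^\flat}/I_\omega$ is constant.
\end{proposition}

The idea is to discard the symplectic factors of the fibers which are seen by $2$-forms on $X$, and to replace the torus factor by an abelian variety.

\begin{proof}
Let $\Delta$ be the horizontal part of $-\frac1p\dv\omega$. Irregularities and holomorphic forms are taken on resolutions.

\medskip\noindent\textit{Step 1.} We make the irregularity of the fibers maximal. Choose a dense Zariski open subset $Z^\circ$ over which $U=X_{\rm sm}\cap f^{-1}(Z^\circ)$ is a topological fiber bundle, with fibers $U_z=(X_z)_{\rm sm}$. The quasi-\'etale covers of $X_z$ correspond to the subgroups $\Gamma\subseteq\pi_1(U_z)$ of finite index. The irregularity of such a cover is $\frac12b_1(\Gamma)$, because exceptional divisors of a resolution are linearly independent in cohomology. It is at most $d$ by Theorem \ref{thm:BB}. Fix $\Gamma$ with $b_1(\Gamma)$ maximal.

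We may take $Z^\circ$ to be an Artin neighborhood. Then it is aspherical and its fundamental group is good in the sense of Serre, see \cite[Expos\'e XI]{SGA4} and \cite[I.2.6]{Ser}. Consequently $\pi_1(U_z)\subseteq\pi_1(U)$, and some normal subgroup of finite index of $\pi_1(U)$ meets $\pi_1(U_z)$ inside $\Gamma$. It defines a finite Galois cover $X'\to X$, with group $G$. Let $f'\colon X'\to Z'$ be the Stein factorization. A general fiber $F$ of $f'$ is quasi-\'etale over a fiber of $f$, and its irregularity $g$ does not increase in quasi-\'etale covers. We keep the notation $\omega$ and $\Delta$ on $X'$.

\medskip\noindent\textit{Step 2.} We split the fibers. Let $\alpha=\alpha_1\wedge\dots\wedge\alpha_g$, where the $\alpha_i$ are meromorphic relative $1$-forms giving a basis of the holomorphic $1$-forms on a general fiber. Choose a holomorphic $2$-form $\sigma$ on $X$ and an integer $k\ge0$ such that
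\[
\theta=\alpha\wedge\sigma^k
\]
is nonzero on $F$, with $k$ maximal among all such choices.

Let $\gamma$ be a cover of $F$ as in Theorem \ref{thm:BB}. By Step 1, $\gamma^*\alpha$ is a volume form on $T$. Write $\gamma^*\sigma=\sigma_T+\sum c_j\sigma_j$. Set $W=T\times\prod_{c_j\ne0}S_j$, and let $(P,\Delta_P)$ be the product of the other factors. Thus $\gamma\colon P\times W\to F$. Since $\theta\ne0$ and $\theta\wedge\sigma=0$ on $F$, the form $\gamma^*\theta$ is the pullback of a generator of $K_W$.

We note that $H^0(P,T_P(-\log\Delta_P))=0$. Indeed, $P$ has irregularity zero, so $\operatorname{Aut}^0(P,\Delta_P)$ is a linear algebraic group \cite{Fuj78}. It preserves the finite measure defined by the log pluricanonical form. By Poincar\'e recurrence, it contains neither $\mathbb G_a$ nor $\mathbb G_m$, so it is trivial.

Let $\cT=T_{X'/Z'}(-\log\Delta)$, and let $\cK\subseteq\cT$ be the kernel of contraction with $\theta$. On $P\times W$, outside codimension two, these sheaves become $T_P(-\log\Delta_P)\oplus T_W$ and $T_P(-\log\Delta_P)$. By the vanishing above, the projection is the only retraction of the first onto the second. Its normalized trace is a retraction on $F$. Hence the restriction map $\Hom(\cT|_F,\cK|_F)\to\Hom(\cK|_F,\cK|_F)$ is bijective. By generic base change,
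\[
f'_*\mathcal{H}om(\cT,\cK)\to f'_*\mathcal{H}om(\cK,\cK)
\]
is generically an isomorphism. So there is a unique meromorphic retraction $\cT\bir\cK$ which is regular on general fibers.

Its kernel is a $G$-invariant foliation on $X'$, and the closures of its general leaves are the compact varieties $\gamma(\{x\}\times W)$. The cycle space of $X'$ has countably many components, all compact \cite{Fuj78b}. Therefore these varieties are the general fibers of a $G$-equivariant meromorphic map $a\colon X'\bir\cP$ over $Z'$, with $\cP$ normal and compact. For general $z\in Z'$, the induced map $P\bir\cP_z$ is dominant and generically finite.

\medskip\noindent\textit{Step 3.} We prove that $\cP$ is Moishezon. Let $h\colon N\to Z_1$ be a model of $\cP/G\to Z$, with $N$ a compact K\"ahler manifold and $Z_1$ smooth projective. Its general fibers are dominated by $P$, so they have no $1$-forms. Let $\tau$ be a $2$-form on $N$. If $\tau$ were nonzero on a general fiber, then $\alpha\wedge(\sigma+\tau)^{k+1}$ would have the nonzero K\"unneth component $(k+1)\theta\wedge\tau$ on $P\times W$. This contradicts the choice of $k$, since $\tau$ pulls back to $X$. Hence every $2$-form on $N$ comes from $Z_1$.

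We conclude by a known argument, cf.\ \cite{CH24}. There is a rational class $c=\kappa+h^*\beta$, with $\kappa$ K\"ahler and $\beta$ of type $(2,0)+(0,2)$. If $r$ is the relative dimension of $h$, then $b=h_*(c^r)$ is a positive rational number, and $h_*(c^{r+1})=h_*(\kappa^{r+1})+(r+1)b\beta$. Thus
\[
c-\frac{h^*h_*(c^{r+1})}{(r+1)b}=\kappa-\frac{h^*h_*(\kappa^{r+1})}{(r+1)b}
\]
is rational. Adding the pullback of a sufficiently ample class gives a rational K\"ahler class. So $N$ is projective.

\medskip\noindent\textit{Step 4.} We factor the fiber integral. By Step 3 there is a relative form $\eta$ of degree $p$ on $\cP/Z'$. The function $\omega/(a^*\eta\wedge\theta^p)$ has neither zeros nor poles on a general $\{x\}\times W$, so it comes from $\cP$. Changing $\eta$, we get
\[
\omega=a^*\eta\wedge\theta^p,
\]
and the pullback of $\eta_z$ to $P$ has divisor $-p\Delta_P$.

Let $\mathbb V$ be the local system of the groups $H^1(\widetilde F,\Z)$ of the resolved fibers, over a $G$-invariant Zariski open subset of $Z'$. Let $\epsilon$ be a local generator of $\bigwedge^{2g}\mathbb V$, and set $\|\alpha\|^2=|\alpha\wedge\bar\alpha/\epsilon|$. The integral of $|\theta|^2$ over a general fiber $\Lambda$ of $a$ is a fixed multiple of
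\[
\|\alpha\|^2\,\Bigl|\int_\Lambda\epsilon\cdot[\sigma]^k[\bar\sigma]^k\Bigr|.
\]
The last factor is locally constant in $\Lambda$, hence constant. By Fubini's theorem,
\begin{equation}\label{eq:factor}
I_\omega=\mathrm{const}\cdot I_\eta\,\|\alpha\|^2 .
\end{equation}

\medskip\noindent\textit{Step 5.} We polarize $\mathbb V$; compare the approximation of torus fibrations in \cite{CHL19}. A $G$-invariant K\"ahler class on an equivariant resolution of $X'$ gives a flat $G$-invariant real polarization $Q$ of the Hodge filtration $F^1\subseteq\mathbb V\otimes\OO$. Flat $G$-invariant alternating forms make up a vector space defined over $\Q$. Choose a rational one $Q'$ close to $Q$, and write $Q'(x,y)=Q(\psi x,y)$. Then $\psi$ is flat, $G$-equivariant, self-adjoint for $Q$ and close to the identity. So is its square root $\rho$, defined by the binomial series, and $Q'(x,y)=Q(\rho x,\rho y)$.

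The filtration $\rho^{-1}F^1$ is therefore polarized by $Q'$. It defines an abelian scheme $\cA$ with a $G$-action over a Zariski open subset of $Z'$, which is algebraic by \cite[4.4.3]{Del71}. The relative volume form $\alpha'=\rho^{-1}\alpha$ on $\cA$ satisfies $I_{\alpha'}=\mathrm{const}\cdot\|\alpha\|^2$. By \eqref{eq:factor} and \eqref{eq:growth}, the ratio of $\alpha'$ to a rational relative volume form has polynomial growth at general points of every boundary divisor. Hence $\alpha'$ is rational.

\medskip\noindent\textit{Step 6.} Each element of $G$ multiplies $\alpha$, $\theta$ and $\alpha'$ by one and the same function on $Z'$, and it fixes $\omega$. So the form $\eta\wedge\alpha'^{\,p}$ on $\cP\times_{Z'}\cA$ is $G$-invariant. It descends to a relative form $\omega^\flat$ of degree $p$ on a smooth projective model $X^\flat\to Z$ of the quotient. By \eqref{eq:factor}, $I_{\omega^\flat}/I_\omega$ is constant.

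It remains to choose a model on which $\omega^\flat$ is klt-trivial. Write the horizontal part of $\frac1p\dv\omega^\flat$ as $E-B$, with $E,B\geq0$ having no common component. We may assume that $E+B$ is snc and that $B$ has smooth support \cite[Proposition 2.36]{KM98}. Its coefficients are less than $1$. Over a general fiber, every divisor with center in $E$ then has log discrepancy greater than $1$ for $B-E$.

This fiber is dominated, generically finitely, by $P\times\cA_z$, where the pulled back form has no zeros. A prime divisor of $P\times\cA_z$ thus induces a divisor of log discrepancy at most $1$ over the fiber. It follows that the pullback of $E$ to a resolution is exceptional over $P\times\cA_z$. So $K_{X^\flat}+B$ has numerical dimension zero on the general fibers. By \cite{Gon11} and \cite[Theorem 2.12]{HX13}, $(X^\flat,B)$ has a good minimal model over $Z$. It contracts $E$, and it is the required model.
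\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We may assume that $0,1\in\Phi$. The conclusion of Theorem \ref{thm:main} says that there is a form $s$ of degree $m$ with $\dv s+m\Delta=f^*H$, for a very ample divisor $H$. This is invariant under crepant bimeromorphic maps over $Z$, and it passes to multiples of $m$. By Theorem \ref{thm:mmp}, we may thus assume that $(X,\Delta)$ is strongly $\Q$-factorial and dlt. There are two cases, according to whether $\lfloor\Delta\rfloor$ dominates $Z$. Below, \emph{bounded} means bounded in terms of $n$, $\Phi$ and $v$.

\begin{lemma}\label{lem:case1}
Theorem \ref{thm:main} holds if $\lfloor\Delta\rfloor$ does not dominate $Z$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We bound the index of a general fiber $(F,\Delta_F)$, which is klt. By Theorem \ref{thm:known}(1) applied to the factor $(R,\Delta_R)$ of Theorem \ref{thm:BB}, there is a bounded $p_0$ with $p_0\Delta_F$ integral. Let $N$ be the order of the torsion sheaf $\OO_F(p_0(K_F+\Delta_F))$, and $\widetilde F\to F$ the associated quasi-\'etale $\mu_N$-cover. On $\widetilde F$ this sheaf has a generator $\tau$, on which $\mu_N$ acts by a faithful character. Let $\mu_N$ act on the coordinate $s$ of $\PP^1$ so that $s\tau$ is invariant. Then $s\tau$ is a klt-trivial relative form of degree $p_0$ on $(\widetilde F\times\PP^1)/\mu_N\to\PP^1/\mu_N$. Its moduli part has coefficient $1/(p_0N)$ at the origin. So $N$ is bounded by Theorem \ref{thm:moduli}.

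Hence $p(K_F+\Delta_F)\sim0$ for a bounded $p$. This proves the lemma if $Z$ is a point. Assume that $e=\dim Z>0$.

\medskip\noindent\textit{Step 2.} A rational section of the rank one sheaf $f_*\OO_X(pK_X+\lfloor p\Delta\rfloor)$ gives a klt-trivial relative form $\omega$ of degree $p$, with
\begin{equation}\label{eq:D}
\tfrac1p\dv(\omega\wedge\xi^p)+\Delta=f^*D
\end{equation}
in the notation of Section \ref{sub:forms}. Here $D$ is an ample $\Q$-divisor of volume $v$. Let $\M=\M(\omega)$, and let $q$ be as in Theorem \ref{thm:moduli}. By \eqref{eq:cbf}, $(Z,B_Z+\M)$ is generalized lc with $K_Z+B_Z+\M_Z=D$, and $q\M$ is b-Cartier.

We control $B_Z$ as in \cite{FM00}. For a prime divisor $Q\subseteq Z$, take a prime divisor $E\subseteq X$ dominating it, with coefficient $b\in\Phi$ in $\Delta$. By \eqref{eq:lct},
\[
0\le\lambda_Q=\frac{1-b-j/q}{e_E}\qquad\text{for some integer }0\le j\le q.
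\]
Hence the coefficients of $B_Z$ lie in a fixed DCC subset of $[0,1]\cap\Q$.

\medskip\noindent\textit{Step 3.} By Theorem \ref{thm:known}(3), $\M$ descends to a divisor $M$ on a smooth model $\Zb$ with a very ample divisor $A$, such that $A^e$ and $M\cdot A^{e-1}$ are bounded. The divisor $K_{\Zb}+(e+1)A+qM$ is free by Castelnuovo--Mumford regularity, and it has bounded degree. So the couples $(\Zb,\OO(qM))$ belong to a bounded family. By Theorems \ref{thm:moduli} and \ref{thm:uniform}, $|lM|$ is free for a bounded multiple $l$ of $q$.

Pull $|lM|$ back to a high resolution of $Z$, and let $\Theta$ be the image in $Z$ of a general member. Then $(Z,B_Z+\frac1l\Theta)$ is an lc pair with coefficients in a fixed DCC set, and $l(K_Z+B_Z+\frac1l\Theta)-lD$ is principal. By Theorem \ref{thm:known}(2), $mD$ is Cartier and very ample for a bounded multiple $m$ of $l$. We conclude by \eqref{eq:D}.
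\end{proof}

\begin{lemma}\label{lem:case2}
Assume Theorem \ref{thm:main} in dimension $n-1$. Then it holds in dimension $n$ if $\lfloor\Delta\rfloor$ dominates $Z$.
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $H_0$ be very ample on $Z$, and $\Theta\in|6nf^*H_0|$ general. The pair $(X,\Delta-\frac12\lfloor\Delta\rfloor+\frac12\Theta)$ is klt. Its log canonical class is not pseudoeffective, as one sees on the general fibers of $f$. Run an MMP as in Theorem \ref{thm:mmp}. Each contracted ray is also negative for the pair without $\Theta$, so it contains a curve $C$ with $-2n+3n\,f^*H_0\cdot C<0$. Hence all steps are over $Z$, and they are crepant for $K_X+\Delta$.

Replacing $X$ by the last model, we have an lc pair $(X,\Delta)$ and a projective fibration $h\colon X\to W$ over $Z$, such that $\lfloor\Delta\rfloor$ is $h$-ample and $\dim W<n$. Let $S$ be the normalization of a component of $\lfloor\Delta\rfloor$ which dominates $W$. Let $S\to W'\to W$ be the Stein factorization, and $\delta'=\deg(W'/W)$. By Theorem \ref{thm:known}(1), $p(K_X+\Delta)$ is trivial on the general fibers of $h$ for a bounded $p$.

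\medskip\noindent\textit{Step 2.} We show that $\delta'$ is bounded. Since $W$ need not be algebraic, we pass to a universal family. Over a Zariski open subset of $W$, let $W^+$ be the frame bundle of the direct image of an $h$-very ample line bundle. The embedded fibers and the restrictions of the components of $\Delta$ define a holomorphic map from the connected manifold $W^+$ to a product of Hilbert schemes. Let $T$ be the Zariski closure of its image.

Being a normal lc pair with $p(K+\Delta)\sim0$ is a constructible condition, and it holds on a dense subset of $T$. So Theorem \ref{thm:known}(4) applies to the universal pair over a dense open subset of $T$. Over a smaller open subset, the components of the fibers of the divisor corresponding to $S$ form a finite \'etale cover, whose connected components have bounded degree. Its pullback to $W^+$ agrees generically with the pullback of $W'$, which is connected. Hence $\delta'$ is bounded.

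\medskip\noindent\textit{Step 3.} Write $K_S+\Delta_S=(K_X+\Delta)|_S$. This is a compact K\"ahler lc pair with coefficients in $D(\Phi)$. Its canonical fibration is given by the Stein factorization $S\to Z'\xrightarrow{\pi}Z$. The main component of $W\times_ZZ'$ has degree $\delta=\deg\pi$ over $W$, and $W'$ dominates it. So $\delta$ divides $\delta'$, and the Iitaka volume $\delta v$ of $(S,\Delta_S)$ takes finitely many values. By assumption, there is a bounded multiple $m_1$ of $p$ such that $m_1(K_S+\Delta_S)$ is the pullback of a very ample line bundle $H'$ on $Z'$.

Over a Zariski open subset of $W$, we have $\OO(m_1(K_X+\Delta))=h^*\mathcal L$ for a line bundle $\mathcal L$. A nonzero $s\in H^0(Z',H')$ gives a section of the pullback of $\mathcal L$ to $W'$. Its norm $N(s)$ is a section of $\mathcal L^{\delta'}$, that is, a form of degree $m_2=\delta'm_1$ on a Zariski open subset of $X$. For divisible $k$, the section $s^k$ takes values in the pullback of a line bundle on $Z$, and
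\[
N(s)^k=f^*\bigl(\operatorname{Nm}_{Z'/Z}s^k\bigr)^{\delta'/\delta}.
\]
Hence $N(s)$ is meromorphic on $X$, and
\[
\dv N(s)+m_2\Delta=\frac{\delta'}{\delta}\,f^*\pi_*(\dv s).
\]
The divisor $\pi_*(\dv s)$ is Cartier, being the norm of a Cartier divisor. So $m_2(K_X+\Delta)$ is the pullback of the line bundle $H=(\operatorname{Nm}H')^{\delta'/\delta}$.

Given $z_1\ne z_2$ in $Z$, some $s$ vanishes at a point over $z_1$ and at no point over $z_2$. Thus $|H|$ is free and defines an injective morphism. Its image has degree $m_2^{\dim Z}v$, and $Z$ is its normalization. The couples $(Z,H)$ therefore form a bounded family, and a bounded power of $H$ is very ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The canonical fibration exists by Theorem \ref{thm:abundance}. The case $n=0$ is trivial, and Lemmas \ref{lem:case1} and \ref{lem:case2} give the induction step.
\end{proof}

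We end with the two examples announced in the introduction.

\begin{example}\label{ex:volume}
For odd $k\ge3$, let $S_k\to\PP^1$ be a Dolgachev surface with multiple fibers of multiplicities $2$ and $k$. Then $K_{S_k}\sim_\Q(\frac12-\frac1k)F$ for a general fiber $F$. Let $C$ be a curve of genus two. The smooth threefold $X=S_k\times C$ has nef canonical bundle of numerical dimension two, and Iitaka volume $2-\frac4k<2$. If $|mK_X|$ is free, then $m(\frac12-\frac1k)$ is an integer, so $2k$ divides $m$.
\end{example}

\begin{example}\label{ex:kahler}
Let $E$ be an elliptic curve, $E\to\PP^1$ a double cover with hyperplane class $H$, and $\eta\in\operatorname{Pic}^0E$ of order $k$. Let $C\to E$ be a smooth double cover defined by $2H+\eta$ and a section of its square. The twistor family of a two-dimensional torus has relative canonical bundle $\OO_{\PP^1}(-2)$. Its pullback to $C$ is a compact complex threefold whose canonical bundle is the pullback of $\eta$, and has order $k$. So Theorem \ref{thm:main} fails without the K\"ahler condition, even when $K_X$ is semi-ample.
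\end{example}

\end{document}
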